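\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\Gm}{\Gamma}
\newcommand{\hyp}{\mathfrak H}
\newcommand{\A}{\mathcal A}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Vc}{\mathcal V}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\rmrk}[1]{\par\medskip\noindent\emph{#1.}\ }

\begin{document}

\title[Lattice points in quaternionic hyperbolic spaces]{The lattice point
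remainder in quaternionic hyperbolic spaces of large dimension, with an
extension to complex hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary lattice $\Gm$ in $\Sp(n,1)$ and arbitrary points $z,w$ of
quaternionic hyperbolic space, we show that the number of $\gamma\in\Gm$
with $\cosh d(z,\gamma w)\le Y$ is $c_\Gm Y^{4n+2}+O(Y^{4n+\e})$ once $n$
is large in terms of~$\e$. The exponent $4n$ cannot be lowered, and the
spectral method gives $4n+1-\frac1{4n+1}$. The proof uses additive
combinatorics to reduce the count to a ball problem for quasicrystals
in~$\RR^4$. For lattices in $\mathrm U(n,1)$ the same reduction lowers the
exponent from $2n-1+\frac1{2n+1}$ to $2n-\frac43+\e$.
\end{abstract}

\maketitle

\section{Introduction}

The number of points of a lattice orbit in a large ball of a hyperbolic
space is asymptotically proportional to the volume of the ball. To find
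the size of the remainder is the hyperbolic lattice point problem. For the
hyperbolic plane it was studied by Huber~\cite{Hu}, Patterson~\cite{Pa}
and Selberg (see \cite[Chapter~12]{Iw}), for real hyperbolic spaces by
Lax--Phillips~\cite{LP} and Levitan~\cite{Le}, and for all symmetric
spaces of rank one by G\"unther~\cite{Gu} and
Bruggeman--Miatello--Wallach~\cite{BMW}. In real hyperbolic spaces there
are also lower bounds, due to Phillips--Rudnick~\cite{PR}, and recently
much stronger upper bounds for almost all base points, in this and in
related counting problems; see Chatzakos--Dimakis~\cite{CD} and
Voskou~\cite{Vo}.

For a fixed pair of points the standard argument runs as follows. One
smooths the boundary of the ball, expands in eigenfunctions of the Laplace
operator, and estimates the tempered spectrum by absolute values. Suppose
that the space has real dimension~$d$ and that the ball of radius $R$ has
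volume of order~$Y^h$, where $Y=\cosh R$. Then the outcome is the
remainder
\begin{equation}\label{spectral}
O\bigl(Y^{hd/(d+1)+\e}\bigr)\,;
\end{equation}
see~\cite{BMW}. We know of no better bound in the literature for general
lattices and general points in complex or quaternionic hyperbolic spaces.

In this article we determine the true exponent for quaternionic hyperbolic
spaces, up to a quantity that tends to zero as the dimension grows. We
also lower the exponent for complex hyperbolic spaces by almost~$1/3$.

We need some notation to state the results. Let $\FF$ be $\CC$ or the
algebra $\HH$ of quaternions, and let $a=\dim_\RR\FF$. The group
$G=\mathrm U(n,1;\FF)$ acts on the hyperbolic space $\hyp$ of dimension
$n$ over~$\FF$; for $\FF=\HH$ it is $\Sp(n,1)$. We scale the metric so
that the sectional curvatures fill the interval $[-4,-1]$. Then $d=an$ and
$h=a(n+1)-2$. The Haar measure of $G$ is the one that projects to the
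volume of~$\hyp$. For a lattice $\Gm\subset G$, cocompact or not, and for
$z,w\in\hyp$ we put
\[
N(Y)=\#\{\gamma\in\Gm\;:\;\cosh d(z,\gamma w)\le Y\}\,.
\]
For $\FF=\HH$ the exponent in \eqref{spectral} is $4n+1-\frac1{4n+1}+\e$.

\begin{mainthm}\label{thmA}
For each $\e>0$ there is $n_0$ with the following property. If $n\ge n_0$,
then for each lattice $\Gm\subset\Sp(n,1)$ and all $z,w\in\hyp$
\[
N(Y)=\frac{\pi^{2n}}{(2n+1)\,(2n-1)!\,\vol(\Gm\backslash G)}\,Y^{4n+2}
+O\bigl(Y^{4n+\e}\bigr)\qquad(Y\ge1)\,.
\]
The implied constant depends on $\e$, $\Gm$, $z$ and~$w$.
\end{mainthm}

Let $\beta_n$ be the infimum of the numbers $\beta$ such that this formula
holds with remainder $O(Y^\beta)$ for all lattices in $\Sp(n,1)$ and all
pairs of points. An integral lattice has large jumps in its counting
function. Together with Theorem~\ref{thmA} this familiar observation gives
the following result.

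\begin{mainthm}\label{thmB}
We have $\beta_n\ge4n$ for all $n\ge 2$, and
$\lim_{n\to\infty}(\beta_n-4n)=0$.
\end{mainthm}

For $\FF=\CC$ the exponent in \eqref{spectral} is $2n-1+\frac1{2n+1}+\e$.
Here small eigenvalues may contribute to the main term $M(Y)$, which is
defined in~\eqref{M}.

\begin{mainthm}\label{thmC}
For each $\e>0$ there is $n_0$ with the following property. If $n\ge n_0$,
then for each lattice $\Gm\subset\mathrm U(n,1;\CC)$ and all $z,w\in\hyp$
\[
N(Y)=M(Y)+O\bigl(Y^{2n-4/3+\e}\bigr)\qquad(Y\ge1)\,.
\]
\end{mainthm}

The proofs give an $n_0$ that is doubly exponential in a power of~$1/\e$.
They do not determine $\beta_n$ for any single~$n$, and we do not claim
that the exponent in Theorem~\ref{thmC} is optimal. Lattices in $\Sp(n,1)$
are arithmetic for $n\ge2$, but we make no use of that.

The exponents have a Euclidean origin. Points of $\hyp$ are represented by
vectors in $\FF^{n+1}$, and $\cosh d(z,w)=|\langle z,w\rangle|$ for a
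Hermitian form $\langle\cdot,\cdot\rangle$. So we count the values
$\langle z,\gamma w\rangle$ in a ball of radius $Y$ in $\FF\cong\RR^a$. If
$\Gm$, $z$ and $w$ are integral, these values lie in a Euclidean lattice.
The savings $Y^2$ and $Y^{4/3}$ over the main term are then those of the
four-dimensional ball problem and of Sierpi\'nski's bound in the circle
problem. We show that in large dimension enough of this structure is
present for all $\Gm$, $z$ and~$w$. Apart from a small error, the
distribution of the values is an average of measures whose large Fourier
coefficients behave under addition like a subset of a lattice. We call
these measures \emph{crystalline}; they are a quantitative relative of the
sets studied by Meyer~\cite{Me}.

Several steps adapt known ideas. Splitting a group element into two halves
to create a bilinear sum is used by Bourgain--Kontorovich~\cite{BK}.
Comparing large spectra at successive thresholds and then applying the
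Balog--Szemer\'edi--Gowers theorem goes back to work on exponential
sums~\cite{BGK}, and appears in the approximate duality theorem of
Ben-Sasson--Lovett--Ron-Zewi~\cite{BLR}. The closest predecessor of
Proposition~\ref{prop-pure} is a theorem of Hosseini--Lovett~\cite{HL},
who also pass to a subset whose spectrum has a small sumset. The Euclidean
part is modeled on the work on ellipsoids by Bentkus--G\"otze~\cite{BG},
G\"otze~\cite{Go} and Buterus--G\"otze--Hille--Margulis~\cite{BGHM}. In
particular, Proposition~\ref{prop-avg} is a version for approximate groups
of the averaging method of Eskin--Margulis--Mozes~\cite{EMM}.

\medskip

The sections are arranged in the following way. In Section~\ref{sect-hyp}
we treat smoothed counts by spectral theory and write orbit sums as
bilinear sums. Section~\ref{sect-spec} contains the additive
combinatorics. In Section~\ref{sect-cr} we define crystalline measures and
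decompose the bilinear sums (Proposition~\ref{prop-dec}). In
Section~\ref{sect-ag} we prove a mean value estimate for approximate
groups, and in Section~\ref{sect-quad} we apply it to quadratic
exponential integrals in~$\RR^4$ (Proposition~\ref{prop-quad}).
Section~\ref{sect-fin} completes the proofs of the three theorems.

\section{Hyperbolic spaces and orbits}\label{sect-hyp}

We fix our conventions in Subsection~\ref{sect-geo}.
Subsection~\ref{sect-sm} contains all the spectral theory that we need. In
Subsection~\ref{sect-bil} we cut the geodesic from $z$ to $\gamma w$ near
its midpoint.

\subsection{Geometry and conventions}\label{sect-geo}
We assume $n\ge3$, and identify $\FF^{n+1}$ with $\RR^D$, where
$D=a(n+1)=h+2$. The Euclidean norm and scalar product are written $|v|$
and $v\cdot v'$. The group $G$ preserves the form
\[
\langle v,v'\rangle=\bar v_0v_0'-\bar v_1v_1'-\dots-\bar v_nv_n'\,.
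\]
The space $\hyp$ consists of the vectors with $\langle v,v\rangle=1$,
modulo right multiplication by scalars of norm one. We fix vectors that
represent $z$ and $w$, and denote them by the same letters. In polar
coordinates the volume element is $\sinh^{an-1}r\,\cosh^{a-1}r\,dr$ times
the surface measure of the unit sphere $S^{an-1}$.

\rmrk{Parameters} Throughout, $\theta\in(0,1/100]$ is fixed, $X$ is large,
and $L=\sqrt X$. We put $b=10^{-3}$ and $e(x)=e^{2\pi ix}$. Implied
constants may depend on $\theta$, $n$, $\Gm$, $z$ and~$w$. In contrast,
the letter $C$ denotes \emph{absolute} constants, not always the same. A
quantity is \emph{negligible} if it is $O_A(X^{-A})$ for all~$A$. The
symbol $\EE$ denotes the average over a finite family, and for a subset
$H$ of an abelian group $jH$ is the $j$-fold sumset.

\subsection{Smooth counts}\label{sect-sm}
We write the points in the spectrum of the Laplace operator $\Delta\ge0$
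on $\Gm\backslash\hyp$ as $s(h-s)$, with $\operatorname{Re}s=h/2$ or
$s\in(h/2,h]$. The corresponding spherical function satisfies
\begin{equation}\label{sph}
\Phi_s(r)\ll(1+r)\,e^{(\operatorname{Re}s-h)r}\,,
\end{equation}
uniformly in $s$; see \cite[Chapter~IV]{He}. For fixed $s$ all derivatives
of $\Phi_s$ are bounded, since it is a matrix coefficient of a smooth
vector in a unitary representation.

The spectrum below $h^2/4$ is discrete~\cite{La}. Let $u_j$ run through an
orthonormal basis of real eigenfunctions with parameter $s_j>h-2$, the
norm being that of $L^2(\Gm\backslash G)$. There are finitely many of
them. We put
\begin{equation}\label{M}
\vartheta(r)=\sum_ju_j(z)u_j(w)\Phi_{s_j}(r)\,,\qquad
M(Y)=\int_{\cosh r\le Y}\vartheta(r)\,d\vol\,,
\end{equation}
where $r$ is the distance to a fixed point of~$\hyp$.

Kostant~\cite{Ko} showed that each non-trivial irreducible spherical
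unitary representation of $\Sp(n,1)$, $n\ge2$, has
$\operatorname{Re}s\le4n=h-2$. So for $\FF=\HH$ only the constant function
occurs in \eqref{M}, and
\begin{equation}\label{MH}
M(Y)=\frac{2\pi^{2n}}{(2n-1)!\,\vol(\Gm\backslash G)}
\int_1^Y(x^2-1)^{2n-1}x^3\,dx\,.
\end{equation}
This is the main term in Theorem~\ref{thmA} up to $O(Y^{4n})$.

\begin{lem}\label{lem-sm}
Let $\kappa(r)$ be smooth and supported where $\cosh r\asymp X$, with
$\kappa^{(j)}\ll_jX^{2\theta j}$ for all $j\ge0$. Then
\[
\sum_{\gamma\in\Gm}\kappa\bigl(d(z,\gamma w)\bigr)
=\int_\hyp\kappa(r)\vartheta(r)\,d\vol+O\bigl(X^{h-2}\log X\bigr)\,.
\]
\end{lem}

\begin{proof}
The sum is the kernel of the operator $\tilde\kappa(\Delta)$, where
$\tilde\kappa(\lambda)=\int\kappa\Phi_s\,d\vol$ for $\lambda=s(h-s)$. The
eigenfunctions $u_j$ give the main term. By local elliptic regularity,
$f\mapsto((1+\Delta)^{-n-1}f)(z)$ is a bounded functional on $L^2$, and
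likewise at~$w$. Hence the rest of the kernel is
\[
\ll\sup_{\operatorname{Re}s\le h-2}(1+\lambda)^{2n+2}
|\tilde\kappa(\lambda)|\,.
\]
For real $s$ this is $O(X^{h-2}\log X)$ by~\eqref{sph}. For
$\operatorname{Re}s=h/2$ we apply \eqref{sph} to the transform of
$(1+\Delta)^{2n+2}\kappa$. That gives $O(X^{h/2+8\theta(n+1)}\log X)$,
which is smaller.
\end{proof}

\subsection{Bilinear sums}\label{sect-bil}
We fix $\varphi\in C_c^\infty((0,1/6))$ with $0\le\varphi\le1$ and
$\varphi=1$ on $[1/200,1/8]$. For points $x_1,x_2\in\hyp$ at distance $r$
we put
\[
\omega(r)=\int_\hyp\varphi\Bigl(\frac{\cosh d(x,x_1)}L\Bigr)\,
\varphi\Bigl(\frac{\cosh d(x,x_2)}L\Bigr)\,dx\,.
\]

\begin{lem}\label{lem-om}
For $bX/2\le\cosh r\le4bX$ we have $\omega(r)\gg1$, and
$\omega^{(j)}(r)\ll_j1$ for all $j\ge0$.
\end{lem}

\begin{proof}
For large $X$ the number $\cosh(r/2)/L$ lies in $[0.015,0.045]$. So the
integrand equals $1$ on the unit ball around the midpoint of $x_1$
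and~$x_2$. On the support of the integrand both distances are at most
$r/2+O(1)$. Since the curvature is at most $-1$, the support stays within
a bounded distance of the midpoint.

Now let $x_2$ move along a geodesic through~$x_1$. Then
$|\langle x,x_2\rangle|^2$ is a linear combination of $e^{2r}$, $1$
and~$e^{-2r}$. For $x$ in the support it is $O(X)$ on an interval of
length one, and hence so are its derivatives. This bounds the derivatives
of the integrand.
\end{proof}

For $g\in G$ let $\Pc_g$ be the family of those vectors
$P=g^{-1}\gamma z$, $\gamma\in\Gm$, for which $|P_0|\le L/6$. We count
them with multiplicity. In the same way we define $\Qc_g$, with $w$
instead of~$z$. Since $|P|^2=2|P_0|^2-1$, all these vectors have norm at
most~$L/4$. On $\FF\cong\RR^a$ we consider the measure
\begin{equation}\label{sg}
\sigma_g=\sum_{P\in\Pc_g}\sum_{Q\in\Qc_g}
\varphi(|P_0|/L)\,\varphi(|Q_0|/L)\,\delta_{\langle P,Q\rangle/X}\,.
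\end{equation}
It is supported in $|u|\le1/16$. Unfolding the sum over $P$ gives, for
each bounded function $\Psi$ on~$\FF$,
\begin{equation}\label{unf}
\sum_{\gamma\in\Gm}\omega\bigl(d(z,\gamma w)\bigr)\,
\Psi\bigl(\langle z,\gamma w\rangle/X\bigr)
=\int_{\Gm\backslash G}\int\Psi\,d\sigma_g\,dg\,.
\end{equation}

\begin{lem}\label{lem-sep}
Uniformly in $g$, each of the families $\Pc_g$ and $\Qc_g$ has $O(L^h)$
members, and has $O(L^4)$ members in any unit cube of~$\RR^D$.
\end{lem}

\begin{proof}
Since $\Gm$ is discrete, a ball in $\hyp$ of fixed radius contains
$\gamma z$ for only $O(1)$ elements $\gamma$, wherever its center lies. A
comparison of volumes gives the first statement.

Let $P_*$ be a member in the given cube. For the other members $P$ in the
cube we have $\langle P_*,P-P_*\rangle\ll L$. So they fall into $O(L^a)$
classes on each of which $\langle P_*,P\rangle$ varies by at most~$1$. For
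$P$ and $P'$ in the same class
\[
\langle P,P'\rangle=1+\langle P_*,P'-P\rangle+\langle P-P_*,P'-P\rangle
\ll1\,.
\]
Each class thus has bounded diameter in $\hyp$, and has $O(1)$ members.
\end{proof}

So the families fill a ball of radius about $L$ in $\RR^D$ up to a power
of $L$ that does not depend on~$D$. From here on this is all that we use
about them.

\section{Large spectra}\label{sect-spec}

The set of frequencies at which an exponential sum is large need not be
closed under addition, even approximately. A union of pieces of unrelated
lattices shows this. In this section we extract from a family as in
Lemma~\ref{lem-sep} a subfamily for which sums of such frequencies remain
sparse.

\rmrk{Two tools} Let $H$ be a finite non-empty subset of an abelian group,
and let $K\ge2$. We use the following theorems; see
\cite[Chapters 2 and~6]{TV}.
\begin{itemize}
\item \emph{Balog--Szemer\'edi--Gowers.} If $x_1-x_2=x_3-x_4$ has at least
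$|H|^3/K$ solutions in $H$, then there is $H'\subset H$ with
$|H'|\ge K^{-C}|H|$ and $|H'-H'|\le K^C|H'|$.
\item \emph{Pl\"unnecke--Ruzsa.} If $|H-H|\le K|H|$, then
$|jH-j'H|\le K^{j+j'}|H|$ for all $j,j'\ge0$.
\end{itemize}

For $c\ge1$ and a finite non-empty family $\A$ in $\RR^D$ we put
\[
\Omega(\A)=\bigl\{x\in L^{-1}\ZZ^D\;:\;|x|\le L^c,\
|\EE_{P\in\A}\,e(P\cdot x)|\ge L^{-c}\bigr\}\,.
\]

\begin{prop}\label{prop-pure}
Let $c\ge1$, $k\in\ZZ_{\ge1}$ and $\eta>0$. There is $D_0$ such that the
following holds for $D\ge D_0$ and $L\ge L_0(c,k,\eta,D)$. Let $\Pc$ be a
finite non-empty family of vectors in $\RR^D$ of norm at most $L/4$, with
at most $L^{c-D}|\Pc|$ members in any unit cube. Then $\Pc$ has a
non-empty subfamily $\A$ such that $k\Omega(\A)$ has at most $L^{\eta D}$
elements in any unit cube.
\end{prop}

\begin{proof}
By a weight we mean a function $\alpha\colon\Pc\to\CC$ with
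$|\alpha|\le1$. We write
$\check\alpha(x)=\EE_{P\in\Pc}\,\alpha(P)e(P\cdot x)$.

\rmrk{Choice of a threshold} For $i\ge0$ let $\Theta_i$ be the largest
cardinality, over all weights $\alpha$, of the set
\[
\bigl\{x\in L^{-1}\ZZ^D\;:\;|x|\le2^iL^c,\
|\check\alpha(x)|\ge L^{-4^ic}\bigr\}\,.
\]
Let $i_0$ be a positive integer, to be chosen in terms of $c$, $k$
and~$\eta$. For $i\le i_0$ and large $L$ we have
$1\le\Theta_i\le L^{(c+2)D}$. So there is $i<i_0$ with
\[
\Theta_{i+1}\le L^{(c+2)D/i_0}\,\Theta_i\,.
\]
We put $\rho=L^{-4^ic}$ and $K=L^{(c+2)D/i_0}\rho^{-5}$. Then
$\rho\le L^{-c}$, and the threshold belonging to $\Theta_{i+1}$
is~$\rho^4$.

Let $\alpha_0$ be a weight at which $\Theta_i$ is attained, and let $H_0$
be the corresponding set. For $x\in H_0$ we choose $\zeta_x$ of modulus
one with $\zeta_x\check\alpha_0(x)\ge\rho$. For each non-empty
$H\subset H_0$ the function $g_H(P)=\EE_{x\in H}\,\zeta_xe(P\cdot x)$
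satisfies
\begin{equation}\label{gH}
|g_H|\le1\,,\qquad\EE_{P\in\Pc}|g_H(P)|\ge\rho\,.
\end{equation}

\rmrk{A set with small doubling} We apply \eqref{gH} to $H_0$. The
Cauchy--Schwarz inequality gives
$\EE_{x,x'\in H_0}|\check1(x-x')|\ge\rho^2$. So a proportion at least
$\rho^2/2$ of the pairs have $|\check1(x-x')|\ge\rho^2/2\ge\rho^4$. Their
differences lie in a set with at most $\Theta_{i+1}$ elements. Hence the
number of solutions of $x_1-x_2=x_3-x_4$ in $H_0$ is at least
\[
\frac{(\rho^2|H_0|^2/2)^2}{\Theta_{i+1}}\ge\frac{|H_0|^3}K\,.
\]
We obtain $H\subset H_0$ with $|H|\ge K^{-C}\Theta_i$ and
$|H-H|\le K^C|H|$.

\rmrk{The subfamily} We take
\[
\A=\{P\in\Pc\;:\;|g_H(P)|\ge\rho/2\}\,.
\]
By \eqref{gH} we have $|\A|\ge\rho|\Pc|/2$. Let $\alpha$ be the weight
equal to $\rho/(2g_H)$ on $\A$ and to $0$ elsewhere. For $y\in\Omega(\A)$
\[
\bigl|\EE_{x\in H}\,\zeta_x\check\alpha(x+y)\bigr|
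=\frac\rho2\,\frac{|\A|}{|\Pc|}\,
\bigl|\EE_{P\in\A}\,e(P\cdot y)\bigr|\ge\frac{\rho^3}4\,.
\]
So $|\check\alpha|\ge\rho^3/8\ge\rho^4$ at no fewer than $\rho^3|H|/8$
points of $y+H$. These points have norm at most $2^{i+1}L^c$, and $\alpha$
does not depend on~$y$.

Let $F\subset\Omega(\A)$ be maximal such that the sets $y+H$, $y\in F$,
are disjoint. Then $|F|\,\rho^3|H|/8\le\Theta_{i+1}$, and hence
$|F|\le K^C$. By maximality, $\Omega(\A)\subset F+H-H$. The
Pl\"unnecke--Ruzsa inequality now gives
\begin{equation}\label{HkO}
|H+k\Omega(\A)|\le|F|^k\,|(k+1)H-kH|\le K^{Ck}|H|\,.
\end{equation}

\rmrk{Localization} We majorize the characteristic function of a unit cube
$U$ by a translate of a fixed non-negative Schwartz function whose Fourier
transform is supported in the unit ball. Since $|P-P'|\le L/2$ for
$P,P'\in\Pc$, Poisson summation yields
\[
\sum_{x\in U\cap L^{-1}\ZZ^D}|\check\alpha_0(x)|^2
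\ll_DL^D\,\frac{\#\{(P,P')\;:\;|P-P'|\le1\}}{|\Pc|^2}\ll_DL^c\,.
\]
So for large $L$ the set $H$ has at most $K$ elements in any unit cube. It
therefore contains a subset $H_1$ with $|H_1|\gg_D|H|/K$ whose elements
are more than $1$ apart in the maximum norm. The sets
$x+(U\cap k\Omega(\A))$, $x\in H_1$, are disjoint. With \eqref{HkO} we
conclude that
\[
|U\cap k\Omega(\A)|\ll_DK^{Ck}\le L^{Ck(c+2)D/i_0+5Ck\,4^{i_0}c}\,.
\]
We choose first $i_0$ and then $D_0$ so that both terms in the exponent
are at most $\eta D/3$.
\end{proof}

\section{Crystalline measures}\label{sect-cr}

A smoothly weighted counting measure on $X^{-1}\ZZ^a$ has large Fourier
coefficients only near $X\ZZ^a$. Sums of such frequencies are either very
short or of length about $X$ or more. We turn this property into a
definition, and show that the measures \eqref{sg} are built from measures
that have it.

For a measure $\sigma$ on $\RR^a$ we write
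$\check\sigma(m)=\int e(m\cdot u)\,d\sigma(u)$, and
\[
\Sigma(\sigma)=\bigl\{m\in\ZZ^a\;:\;|m|\le X^3,\
|\check\sigma(m)|\ge X^{-16}\bigr\}\,.
\]
For a probability measure this set is symmetric and contains~$0$.

\begin{defn}
Let $k\in\ZZ_{\ge2}$. A probability measure $\sigma$ supported in
$|u|\le1/16$ is \emph{$k$-crystalline} if $k\Sigma(\sigma)$ has no element
$m$ with $X^\theta\le|m|\le X^{1-\theta}$.
\end{defn}

\begin{lem}\label{lem-cnt}
Let $\sigma$ be $k$-crystalline, $2j\le k$, and $R\ge X$. Then
\[
\#\{m\in j\Sigma(\sigma)\;:\;|m|\le R\}\ll(R/X)^aX^{2a\theta}\,.
\]
\end{lem}

\begin{proof}
Two elements of $j\Sigma(\sigma)$ at distance at most $X^{1-\theta}$ have
distance less than~$X^\theta$. So a set of diameter $X^{1-\theta}$
contains $O(X^{a\theta})$ of them.
\end{proof}

\begin{prop}[Decomposition]\label{prop-dec}
Given $k$ and $\theta$, there is $n_0$ such that the following holds for
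$n\ge n_0$ and all large $X$, uniformly in $g\in G$. The measure
$\sigma_g$ is the sum of a positive measure of mass $O(X^{h-3})$ and a
finite linear combination of $k$-crystalline measures. The coefficients
are positive and have sum $O(X^h)$.
\end{prop}

\begin{proof}
We take $c=33$ and $\eta=\theta/2$. The function $\varphi(|P_0|/L)$ on
$\Pc_g$ is a convex combination of characteristic functions of
subfamilies. So we may replace it by the characteristic function of a
subfamily~$\Pc$.

If $|\Pc|\ge L^{h-6}=L^{D-8}$, then Lemma~\ref{lem-sep} shows that
Proposition~\ref{prop-pure} applies. We remove the resulting subfamily and
repeat, until fewer than $L^{h-6}$ members are left. These contribute a
mass $O(L^{2h-6})=O(X^{h-3})$.

Let $\A$ be one of the removed subfamilies. For $Q\in\Qc_g$ let
$\sigma_{\A,Q}$ be the distribution of $\langle P,Q\rangle/X$ for $P$
uniform in~$\A$. It suffices to show that $\sigma_{\A,Q}$ is
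$k$-crystalline for all but $O(L^{h-6})$ members~$Q$.

We view $m\in\ZZ^a$ as an element of $\FF$. Then
\[
m\cdot\frac{\langle P,Q\rangle}X=P\cdot x_m(Q)\,,\qquad
x_m(Q)=\frac1X\,(Q_0\bar m,-Q_1\bar m,\dots,-Q_n\bar m)\,.
\]
The vector $x_m(Q)$ is additive in $m$, and $Q\mapsto x_m(Q)$ is a
similarity with ratio~$|m|/X$.

Take $\psi\in C_c^\infty((-1/2,1/2)^D)$ equal to $1$ on $[-1/4,1/4]^D$.
The Fourier series of $\psi(P/L)e(P\cdot x)$ gives, for $|P|\le L/4$,
\[
e(P\cdot x)=\sum_{y\in L^{-1}\ZZ^D}\hat\psi\bigl(L(y-x)\bigr)\,
e(P\cdot y)\,.
\]
The coefficients have bounded $\ell^1$-norm, and those with
$|y-x|>L^{\eta-1}$ have a negligible sum. If $m\in\Sigma(\sigma_{\A,Q})$,
then $|x_m(Q)|\le L^5$ and
$|\EE_{P\in\A}\,e(P\cdot x_m(Q))|\ge L^{-32}$. Hence $x_m(Q)$ lies within
$L^{\eta-1}$ of $\Omega(\A)$.

Suppose that $\sigma_{\A,Q}$ is not $k$-crystalline. By additivity there
is $m$ with $X^\theta\le|m|\le X^{1-\theta}$ such that $x_m(Q)$ lies
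within $kL^{\eta-1}$ of $k\Omega(\A)$. We fix $m$ and count these~$Q$. Put
$\delta=|m|/X$, so that $L^{2\theta-1}\le\delta L\le L^{1-2\theta}$. Since
$|x_m(Q)|\le\delta L$, only $O((1+\delta L)^DL^{\eta D})$ elements of
$k\Omega(\A)$ can occur. Each of them confines $Q$ to a ball of radius
$kL^{\eta-1}/\delta$. By Lemma~\ref{lem-sep} the number of such $Q$ is
\[
\ll L^{4+\eta D}(1+\delta L)^D\Bigl(1+\frac{L^\eta}{\delta L}\Bigr)^D
\ll L^{4+2\eta D+(1-2\theta)D}=L^{D+4-\theta D}\,.
\]
There are $O(L^8)$ values of~$m$. The total is $O(L^{D-8})$ as soon as
$\theta D\ge20$.
\end{proof}

\section{Approximate groups}\label{sect-ag}

In the next section Weyl differencing will lead us to count the points of
an approximate group in thin boxes of varying slope. Here we estimate the
mean of the square root of that count.

We give $\RR^4\times\ZZ^4$ the product of Lebesgue measure and counting
measure, denoted by~$\vol$. Let $K\ge1$. A \emph{$K$-approximate group} is
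an open symmetric set $Z\subset\RR^4\times\ZZ^4$ containing $0$ such that
$2Z$ is covered by at most $K$ translates of~$Z$. For real $\tau$,
$\varrho$ and $s$ we consider the box
\[
B(\tau,\varrho,s)=\bigl\{(v,m)\in\RR^4\times\RR^4\;:\;
|v|\le e^{s+\varrho},\ |m-\tau v|\le e^{s-\varrho}\bigr\}\,,
\]
and put $\Vc(\tau,\varrho,s)=\vol(2Z\cap B(\tau,\varrho,s))$. This number
is positive and finite. For a box $B$ and $\lambda>0$ the set $\lambda B$
is the dilate.

\begin{lem}\label{lem-sub}
The function $f=\log\Vc$ is non-decreasing in~$s$. With $E=C\log(2K)$ we
have for all $y\ge0$:
\begin{enumerate}
\item[(a)] $f(\tau,\varrho,s+y)\le f(\tau,\varrho,s)+8y+E$.
\item[(b)] If $|\tau-\tau'|\le e^{-2\varrho}$, then
$f(\tau',\varrho+y,s)\le f(\tau,\varrho,s)+4y+E$.
\item[(c)] If $|\tau-\tau'|=e^{-2\varrho}$, then
\[
f(\tau,\varrho+y,s)+f(\tau',\varrho+y,s)
\le f(\tau,\varrho,s+y)+f(\tau,\varrho,s-y)+E\,.
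\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be a box. The intersection of a translate of $Z$ with a translate
of $\frac12B$ lies in a translate of $2Z\cap B$. The set $4Z$ is covered
by $K^3$ translates of~$Z$. So if $B'$ is covered by $j$ translates of
$\frac12B$, then
\begin{equation}\label{cover}
\vol(4Z\cap B')\le jK^3\vol(2Z\cap B)\,.
\end{equation}
This gives~(a). For (b) we use the coordinates $(v,m-\tau'v)$ to cover
$B(\tau',\varrho+y,s)$ by at most $Ce^{4y}$ translates of
$\frac14B(\tau',\varrho,s)$. The latter set is contained in
$\frac12B(\tau,\varrho,s)$.

For (c), let $B_1=B(\tau,\varrho+y,s)$, $B_2=B(\tau',\varrho+y,s)$, and
$U_i=2Z\cap B_i$. The convolution of the characteristic functions of $U_1$
and $U_2$ vanishes outside $4Z\cap(B_1+B_2)$. Its values are at most
$\vol(4Z\cap2B_1\cap2B_2)$, because each set $U_1\cap(x-U_2)$ lies in a
translate of $4Z\cap2B_1\cap2B_2$. Integration gives
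\[
\vol(U_1)\vol(U_2)\le\vol\bigl(4Z\cap(B_1+B_2)\bigr)\,
\vol(4Z\cap2B_1\cap2B_2)\,.
\]
From $|\tau-\tau'|=e^{-2\varrho}$ we get
\[
B_1+B_2\subset3B(\tau,\varrho,s+y)\,,\qquad
2B_1\cap2B_2\subset4B(\tau,\varrho,s-y)\,.
\]
Two applications of \eqref{cover} complete the proof.
\end{proof}

After averaging over $s$, part (c) becomes an approximate concavity. It
implies that the count can grow only along a narrow range of slopes.

\begin{prop}\label{prop-avg}
Let $\varrho_0\le0$, $s_0\in\RR$ and $S>0$. Let $J$ be a positive integer
such that $\beta=|\varrho_0|/J\le S$. For each compact interval $I$ of
length at least $e^{-2\varrho_0}$ we have
\[
\frac1{|I|}\int_I\Vc(\tau,0,s_0)^{1/2}\,d\tau
\le\Bigl((2K)^C(1+\beta)\,e^{2\beta^2/S}\Bigr)^J\,
\sup_{\tau\in I}\Vc(\tau,\varrho_0,s_0+S)^{1/2}\,.
\]
\end{prop}

\begin{proof}
We put $F(\tau,\varrho)=S^{-1}\int_{s_0}^{s_0+S}f(\tau,\varrho,s)\,ds$.
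Part (b) of Lemma~\ref{lem-sub} holds for $F$ as well. Fix $\tau$,
$\varrho$ and $y\ge0$, and write
$g(s)=f(\tau,\varrho,s+y)-f(\tau,\varrho,s)$. Then $0\le g\le8y+E$, and
\[
\int_{s_0}^{s_0+S}\bigl(g(s)-g(s-y)\bigr)\,ds
=\int_{s_0+S-y}^{s_0+S}g-\int_{s_0-y}^{s_0}g\le y(8y+E)\,.
\]
So for $|\tau-\tau'|=e^{-2\varrho}$ and $0\le y\le S$, part (c) gives
\begin{equation}\label{conc}
F(\tau,\varrho+y)+F(\tau',\varrho+y)\le2F(\tau,\varrho)+2E+8y^2/S\,.
\end{equation}

Let $I'$ be an interval of length $e^{-2\varrho}$, and let $\tau_0\in I'$.
For $\lambda\in\RR$ we consider
\[
I_\lambda=\bigl\{\tau\in I'\;:\;
F(\tau,\varrho+\beta)\ge F(\tau_0,\varrho)+\lambda\bigr\}\,.
\]
By (b) this set is empty for $\lambda>4\beta+E$. Put $E'=2E+4\beta^2/S$.
Let $\tau\neq\tau'$ be in $I_\lambda$, and write
$|\tau-\tau'|=e^{-2(\varrho+y)}$ with $y\ge0$. We claim that
$\lambda\le4y+E'$. For $y\ge\beta$ this is clear. For $y<\beta$ we apply
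\eqref{conc} with $\varrho+y$ and $\beta-y$ in place of $\varrho$ and $y$,
and then~(b):
\[
2F(\tau_0,\varrho)+2\lambda\le2F(\tau,\varrho+y)+2E+8\beta^2/S
\le2F(\tau_0,\varrho)+8y+2E'\,.
\]
This proves the claim. Hence $I_\lambda$ has diameter at most
$|I'|\,e^{-(\lambda-E')/2}$. Integration of the distribution function
gives
\[
\frac1{|I'|}\int_{I'}e^{(F(\tau,\varrho+\beta)-F(\tau_0,\varrho))/2}\,d\tau
\le e^{E'/2}+\frac12\int_{E'}^{E'+4\beta}e^{E'/2}\,d\lambda
=(1+2\beta)\,e^{E'/2}\,.
\]

We multiply by $e^{F(\tau_0,\varrho)/2}$ and integrate over
$\tau_0\in I'$. If $\varrho\ge\varrho_0$, then $I$ can be covered by
subintervals $I'$ in such a way that almost every point lies in at most
two of them. So
\[
\int_Ie^{F(\tau,\varrho+\beta)/2}\,d\tau
\le2(1+2\beta)\,e^{E'/2}\int_Ie^{F(\tau,\varrho)/2}\,d\tau\,.
\]
We use this $J$ times. Finally, $f(\tau,0,s_0)\le F(\tau,0)$ and
$F(\tau,\varrho_0)\le f(\tau,\varrho_0,s_0+S)$ by monotonicity.
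\end{proof}

\section{Quadratic exponential integrals}\label{sect-quad}

Let $W$ be a smooth real function on $\RR^a$ with support in the annulus
$b/2\le|u|\le4b$. It may depend on $X$, provided that it and each of its
derivatives are bounded independently of~$X$. We put
\[
\Psi_t(u)=W(u)\,e(t|u|^2)\,.
\]
In this section we show that for $a=4$ the integral of $\Psi_t$ against a
crystalline measure is on average about as small as it is for the lattice
$X^{-1}\ZZ^4$.

\rmrk{Fourier expansion} We write
$\hat\Psi(m)=\int\Psi(u)e(-m\cdot u)\,du$. If $\Psi$ is smooth and
supported in the annulus, and $\sigma$ is crystalline, then
\begin{equation}\label{fexp}
\int\Psi\,d\sigma=\sum_{m\in\ZZ^a}\hat\Psi(m)\,\check\sigma(m)\,.
\end{equation}
For $|t|\ge X^{2\theta}/2$ we have, for all $A$,
\begin{equation}\label{chirp}
\hat\Psi_t(m)\ll_A
\begin{cases}
|t|^{-a/2}&\text{for all }m\,,\\
|t|^{-A}&\text{if }|m|\le X^\theta\,,\\
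|m|^{-A}&\text{if }|m|\ge|t|\,.
\end{cases}
\end{equation}
The first bound holds because the Fourier transform of $e(t|u|^2)$ has
modulus $|2t|^{-a/2}$. The other two follow by partial integration. In
particular, for $X^{2\theta}\le t\le2X^2$,
\begin{equation}\label{off}
\sum_{m\notin\Sigma(\sigma)}|\hat\Psi_t(m)\,\check\sigma(m)|\ll X^{-4}\,.
\end{equation}

\begin{prop}\label{prop-quad}
Let $a=4$. There is $k$, depending only on $\theta$, such that for all
$k$-crystalline measures $\sigma$ and all $T\in[X^{2\theta},X^2]$
\[
\frac1T\int_T^{2T}\Bigl|\int\Psi_t\,d\sigma\Bigr|\,dt
\ll X^{-2+C\theta}\,.
\]
\end{prop}

\begin{proof}
Let first $T\le X$. By \eqref{chirp} and \eqref{off}, only the terms of
\eqref{fexp} with $m\in\Sigma(\sigma)$ and $X^{1-\theta}<|m|<t$ matter.
They occur only if $t>X^{1-\theta}$, and by Lemma~\ref{lem-cnt} there are
$O(X^{8\theta})$ of them. Their sum is $O(X^{-2+10\theta})$. From now on
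$X\le T\le X^2$.

\rmrk{A set of frequencies} We put
\[
K=X^{\theta^3},\qquad l=\lceil30\,\theta^{-3}\rceil\,,\qquad
i_1=\lfloor13\,\theta^{-3}\rfloor+1\,,\qquad k=2(20l)^{i_1}\,.
\]
For large $X$ the set $k\Sigma(\sigma)$ has at most $X^{13}<K^{i_1}$
elements. So for some $i<i_1$ the symmetric set $H=(20l)^i\Sigma(\sigma)$
satisfies
\begin{equation}\label{grow}
|20l\,H|\le K|H|\,.
\end{equation}
Lemma~\ref{lem-cnt} applies to $20l\,H$ and to its subsets.

\rmrk{The dual set} We put
\[
p(u)=\EE_{m\in H}\,e(m\cdot u)\,,\qquad
\Lambda=\{u\in\RR^4\;:\;|p(u)|>1/K\}\,.
\]
The function $p$ is real. The set $\Lambda$ is open, symmetric and
$\ZZ^4$-periodic, and contains~$0$. On the torus $\RR^4/\ZZ^4$ we have
$\int p^2=1/|H|$ and $\int p^4\ge1/|2H|\ge1/(K|H|)$. The complement of
$\Lambda$ contributes at most $1/(K^2|H|)$ to the second integral. So
\begin{equation}\label{Llow}
\vol(\Lambda/\ZZ^4)\ge\frac1{2K|H|}\,.
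\end{equation}

Let $u=u_1+\dots+u_j$ with $u_\nu\in\Lambda$. For $m\in H$ we have
\[
\sum_{y\in2H}1_H(m+y)\,e(u_\nu\cdot y)=|H|\,p(u_\nu)\,e(-u_\nu\cdot m)\,.
\]
We take the product over $\nu$, multiply by $e(u\cdot m)$, and sum over
$m\in H$. With \eqref{grow} this gives
\[
\EE_{\mathbf y\in(2H)^j}\,|q_{\mathbf y}(u)|\ge K^{-2j}|H|\,,\qquad
q_{\mathbf y}(u)=\sum_{m\in H}e(u\cdot m)\prod_{\nu=1}^j1_H(m+y_\nu)\,.
\]
So the characteristic function of $j\Lambda$ is at most
$K^{4j}|H|^{-2}\,\EE_{\mathbf y}|q_{\mathbf y}|^2$. The Fourier
coefficients of $|q_{\mathbf y}|^2$ are supported in $2H$ and bounded
by~$|H|$. Integration over the torus gives
\begin{equation}\label{Lup}
\vol(j\Lambda/\ZZ^4)\le K^{4j}/|H|\,.
\end{equation}
Let $U\subset\RR^4$ be a ball of radius $\delta\ge1/X$. We integrate
against a non-negative majorant of $1_U$ with integral $O(\delta^4)$ and
Fourier transform supported in $|m|\le1/\delta$. With Lemma~\ref{lem-cnt}
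we find
\begin{equation}\label{Lloc}
\vol(j\Lambda\cap U)\ll K^{4j}X^{8\theta}\delta^4/|H|\,.
\end{equation}

Take a maximal family of disjoint translates of $\Lambda$ by elements of
$4\Lambda$. By \eqref{Llow} and \eqref{Lup} with $j=5$ it has at most
$2K^{21}$ members. So $4\Lambda$ is covered by that many translates of
$2\Lambda$. In the same way \eqref{grow} shows that $(8l+4)H$ is covered
by at most $K$ translates of $2H$. Hence
\[
Z=2\Lambda\times(4l+2)H
\]
is a $2K^{22}$-approximate group. We use the function $\Vc$ of
Section~\ref{sect-ag} for this~$Z$.

\rmrk{A reproducing kernel} We put
\[
\Kc(u)=p(u)^l\sum_{m\in(l+1)H}e(m\cdot u)\,.
\]
The Fourier coefficients of $\Kc$ lie in $[0,1]$, are supported in
$(2l+1)H$, and equal $1$ on~$H$. Moreover
\begin{equation}\label{Kb}
|\Kc|\le K|H|\,,\qquad\int_{\RR^4/\ZZ^4}|\Kc|\le K\,,\qquad
|\Kc|\le X^{13}K^{-l}\le X^{-17}\ \text{ outside }\Lambda\,.
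\end{equation}
Since $\Sigma(\sigma)\subset H$, we conclude from \eqref{fexp} and
\eqref{off} that
\[
\Bigl|\int\Psi_t\,d\sigma\Bigr|
\le\Bigl|\int\Psi_t*\Kc\,d\sigma\Bigr|+O(X^{-4})
\le\sup_{u_0}|\Psi_t*\Kc(u_0)|+O(X^{-4})\,.
\]

\rmrk{Differencing} Expanding the square gives
$|\Psi_t*\Kc(u_0)|^2\le\int_{|v|\le1}|R(v)|\,dv$, where
\[
R(v)=\int_{\RR^4}W(u+v)W(u)\,e(2tv\cdot u)\,
\Kc(u_0-u-v)\,\overline{\Kc(u_0-u)}\,du\,.
\]
By \eqref{Kb} we always have $R(v)\ll K^2|H|$. If $v\notin2\Lambda$, then
at least one of the two arguments of $\Kc$ lies outside $\Lambda$, and so
$R(v)\ll KX^{-17}$. The product of the last two factors is a trigonometric
polynomial in $u$ with frequencies in $(4l+2)H$ and coefficients
$O(X^{13})$. So $R(v)$ is negligible unless $2tv$ lies within $X^\theta$
of $(4l+2)H$. With $s_0=\theta\log X$ we arrive at
\begin{equation}\label{weyl}
\Bigl|\int\Psi_t\,d\sigma\Bigr|
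\ll K\,|H|^{1/2}\,\Vc(2t,0,s_0)^{1/2}+X^{-4}\,.
\end{equation}

\rmrk{Averaging} We apply Proposition~\ref{prop-avg} with
\[
I=[2T,4T]\,,\qquad\varrho_0=\log(X/T)\,,\qquad S=\theta\log X\,,\qquad
J=\lceil\theta^{-2}\rceil\,.
\]
The hypotheses hold, since $e^{-2\varrho_0}=T^2/X^2\le T$ and
$\beta\le J^{-1}\log X\le S$. We have $e^{2J\beta^2/S}\le X^{2\theta}$ and
$K^J\le X^{2\theta}$. So the factor in front of the supremum is
$O(X^{C\theta})$.

Let $\tau\in I$, and let $(v,m)$ be in $2Z\cap B(\tau,\varrho_0,s_0+S)$.
Then
\[
|v|\le X^{1+2\theta}/T\,,\qquad|m-\tau v|\le X^{2\theta-1}T\,.
\]
Hence $|m|\le5X^{1+2\theta}$. By Lemma~\ref{lem-cnt} there are
$O(X^{16\theta})$ possibilities for $m\in(8l+4)H$. For each of them
$v\in4\Lambda$ lies in the ball of radius $X^{2\theta-1}$ around~$m/\tau$.
By~\eqref{Lloc},
\[
\Vc(\tau,\varrho_0,s_0+S)\ll K^{16}X^{-4+32\theta}/|H|\,.
\]
In \eqref{weyl} the factor $|H|^{1/2}$ cancels, and the proposition
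follows.
\end{proof}

\section{From crystalline measures to lattice points}\label{sect-fin}

We return to the orbit of~$\Gm$. We put $\mu=2$ if $\FF=\HH$, and
$\mu=4/3$ if $\FF=\CC$. The main step is the count in a dyadic shell.

\begin{thm}\label{thm-shell}
For each $\theta\in(0,1/100]$ there is $n_0$ such that for $n\ge n_0$,
each lattice $\Gm\subset G$, all $z,w\in\hyp$ and all large~$X$
\[
N(2bX)-N(bX)=M(2bX)-M(bX)+O\bigl(X^{h-\mu+C\theta}\bigr)\,.
\]
\end{thm}

\begin{proof}
We take $k$ as in Proposition~\ref{prop-quad} if $\FF=\HH$, and $k=2$ if
$\FF=\CC$. Then we take $n_0$ as in Proposition~\ref{prop-dec}.

We fix $V\in C_c^\infty((b^2/4,16b^2))$ with $V\ge0$ and $V=1$ on
$\mathcal J=(b^2,4b^2]$. Two measures on $\RR$ are given by
\begin{align*}
\int f\,d\nu&=\sum_{\gamma\in\Gm}
(Vf)\bigl(|\langle z,\gamma w\rangle|^2/X^2\bigr)\,,\\
\int f\,d\nu_0&=\int_\hyp(Vf)\bigl(X^{-2}\cosh^2r\bigr)\,\vartheta(r)\,
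d\vol\,.
\end{align*}
We have to estimate $\nu(\mathcal J)-\nu_0(\mathcal J)$. The measure $\nu$
is positive, of mass $O(X^h)$. The measure $\nu_0$ has a smooth density,
which is $O(X^h)$ together with each of its derivatives. So
\begin{equation}\label{nu0}
\check\nu_0(t)\ll_AX^h(1+|t|)^{-A}\,.
\end{equation}
Lemma~\ref{lem-sm} gives
\begin{equation}\label{low}
\check\nu(t)-\check\nu_0(t)\ll X^{h-2}\log X
\qquad\text{for }|t|\le X^{2\theta}\,.
\end{equation}

We put $W(u)=V(|u|^2)/\omega(r)$, where $\cosh r=X|u|$. By
Lemma~\ref{lem-om} this function has the properties required in
Section~\ref{sect-quad}. Formula \eqref{unf} becomes
\begin{equation}\label{nuW}
\int f\,d\nu=\int_{\Gm\backslash G}\int W(u)f(|u|^2)\,d\sigma_g(u)\,dg\,.
\end{equation}

\rmrk{Smoothing} Let $T_1=X^{\mu-\theta}$. We enlarge or shrink
$\mathcal J$ by $1/T_1$ at both ends, and convolve the characteristic
function with a smooth probability density rescaled to $[-1/T_1,1/T_1]$.
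This gives functions $f^-\le1_{\mathcal J}\le f^+$ with
\[
\int f^\pm\,d\nu_0=\nu_0(\mathcal J)+O(X^h/T_1)\,,\qquad
\hat f^\pm(t)\ll_A\frac{(1+|t|/T_1)^{-A}}{1+|t|}\,.
\]
Since $\nu$ is positive, it suffices to estimate, for $f=f^\pm$,
\begin{equation}\label{diff}
\int f\,d\nu-\int f\,d\nu_0
=\int_\RR\hat f(t)\bigl(\check\nu(t)-\check\nu_0(t)\bigr)\,dt\,.
\end{equation}

\rmrk{The quaternionic case} By \eqref{low}, the range
$|t|\le X^{2\theta}$ contributes $O(X^{h-2}\log^2X)$ to~\eqref{diff}. The
range $|t|\ge X^2$ is negligible. In the remaining range the contribution
of $\check\nu_0$ is negligible by~\eqref{nu0}. We combine \eqref{nuW} with
Propositions \ref{prop-dec} and~\ref{prop-quad}. Since $\Gm\backslash G$
has finite volume, we get
\[
\frac1T\int_T^{2T}|\check\nu(\pm t)|\,dt\ll X^{h-2+C\theta}+X^{h-3}
\qquad\text{for }X^{2\theta}\le T\le X^2\,.
\]
Summation over $O(\log X)$ dyadic values of $T$ gives the theorem.

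\rmrk{The complex case} Let $\chi$ be smooth, even, supported in $[-1,1]$,
and equal to $1$ on $[-1/2,1/2]$. We split $f=f_0+f_1$, with
$\hat f_0(t)=\hat f(t)\chi(t/X^{2\theta})$. The contribution of $f_0$ to
\eqref{diff} is $O(X^{h-2}\log^2X)$ by~\eqref{low}, and $\int f_1\,d\nu_0$
is negligible by~\eqref{nu0}.

We put $\Psi(u)=W(u)f_1(|u|^2)$. This is a radial function on $\RR^2$
whose profile has total variation $O(1)$. So it is an integral, with
bounded total weight, of characteristic functions of disks of radius at
most~$1$. Hence $\hat\Psi(m)\ll(1+|m|)^{-3/2}$. Since $\hat f_1$ vanishes
for $|t|\le X^{2\theta}/2$, the coefficients with $|m|\le X^\theta$ are
negligible by~\eqref{chirp}. The derivatives of $\Psi$ of order $j$ are
$O(T_1^j)$, so the coefficients with $|m|\ge X^{4/3}$ have a negligible
sum. For a $2$-crystalline measure $\sigma$ we obtain from \eqref{fexp}
and Lemma~\ref{lem-cnt}
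\[
\int\Psi\,d\sigma\ll X^{-4}
+\sum_{\substack{m\in\Sigma(\sigma)\\X^{1-\theta}<|m|<X^{4/3}}}|m|^{-3/2}
\ll X^{C\theta}\max_{X\le R\le X^{4/3}}\frac{R^{1/2}}{X^2}
=X^{-4/3+C\theta}\,.
\]
Now \eqref{nuW} and Proposition~\ref{prop-dec} give
$\int f_1\,d\nu\ll X^{h-4/3+C\theta}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and~\ref{thmC}]
The constant $C$ in Theorem~\ref{thm-shell} is absolute. We choose
$\theta$ with $C\theta\le\e$, and sum over the shells with
$2bX=Y,Y/2,Y/4,\dots$, stopping when $X$ is bounded. This gives
$N(Y)=M(Y)+O(Y^{h-\mu+\e})$. For $\FF=\CC$ that is Theorem~\ref{thmC}. For
$\FF=\HH$ we insert~\eqref{MH}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The matrices in $\Sp(n,1)$ with entries in
$\ZZ+\ZZ\mathbf i+\ZZ\mathbf j+\ZZ\mathbf k$ form a lattice $\Gm$, by the
theorem of Borel and Harish-Chandra. Let $z=w=(1,0,\dots,0)$. Then
$|\langle z,\gamma w\rangle|^2$ is an integer for all $\gamma\in\Gm$. So
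$N(Y)$ is constant on each interval $j\le Y^2<j+1$ with $j\in\ZZ_{\ge1}$.
On that interval the main term increases by $\gg j^{2n}$. Hence the
remainder is not $o(Y^{4n})$, and $\beta_n\ge4n$. Theorem~\ref{thmA} gives
$\beta_n\le4n+\e$ for $n\ge n_0(\e)$.
\end{proof}

\section*{List of notations}

{\footnotesize\noindent
\begin{tabular}{@{}ll@{\qquad}ll@{}}
$a$, $h$, $N(Y)$, $\beta_n$ & Section 1 &
$\Omega(\A)$ & Section \ref{sect-spec}\\
$b$, $C$, $D$, $L$, $X$, $\theta$ & Subsection \ref{sect-geo} &
$\check\sigma$, $\Sigma(\sigma)$ & Section \ref{sect-cr}\\
$M(Y)$, $\vartheta$, $\Phi_s$ & Subsection \ref{sect-sm} &
$B(\tau,\varrho,s)$, $\Vc$ & Section \ref{sect-ag}\\
$\Pc_g$, $\Qc_g$, $\sigma_g$, $\omega$ & Subsection \ref{sect-bil} &
$W$, $\Psi_t$ & Section \ref{sect-quad}
\end{tabular}}

\tableofcontents

\end{document}
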